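\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\CD}{\mathrm{CD}(0,\infty)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[The Bishop volume problem for graphs]{Heat kernel geometry and the Bishop volume problem for graphs}
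\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The discrete Bishop problem asks how fast the balls of a nonnegatively curved graph of degree at most $d$ can grow. Under the Bakry--\'Emery condition $\CD$ we prove
\[
	|B(x,r)|\le C_d\,r^{\lfloor d/2\rfloor}
\]
for all vertices $x$ and all $r\ge1$. The exponent is optimal for every $d$. Under nonnegative Ollivier curvature we prove polynomial growth, with an exponent depending only on $d$. The proofs study the heat kernel as a function of its pole, through its Fisher metric and its Nash entropy.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=(V,E)$ be a connected simple graph, finite or infinite, with all degrees at most $d$, where $d\ge2$. Fix a function $m:V\to\{1,\dots,d\}$ and put
\[
	\Delta f(x)=\frac1{m(x)}\sum_{y\sim x}\bigl(f(y)-f(x)\bigr).
\]
The choices $m=1$ and $m=\deg$ give the combinatorial and the normalized Laplacian. Two notions of nonnegative Ricci curvature are in common use for $\Delta$: the Bakry--\'Emery condition $\CD$ \cite{BE,LY} and Ollivier's transport condition \cite{Oll09}. Both are recalled in Section~2. On a manifold, Bishop's theorem bounds the volume of balls by the Euclidean volume. A discrete counterpart is asked for in Ollivier's list of problems \cite{Oll10}, and Cushing, Liu and Peyerimhoff conjectured one, in the form of polynomial growth, under $\CD$ \cite{CLP}.

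Volume doubling was first obtained under stronger conditions: a nonlinear curvature-dimension inequality \cite{HLLY}, and $\mathrm{CD}(0,n)$ with $n<\infty$ \cite{Mun19}. Salez showed that both notions above exclude bounded-degree expanders \cite{Sal}. Under $\CD$ alone, doubling was recently proved for edge-regular graphs \cite{BPS} and then, for $m=1$, in general \cite{GHH}. These results give some exponent depending on $d$, but not the optimal one. For Ollivier curvature, Hutchcroft and M\"unch proved the bound $\log|B(x,r)|\le e^{C\sqrt{\log r}}$ on average over $x$ and conjectured polynomial growth \cite{HM}. Zhou obtained a pointwise subexponential bound \cite{Zho}. (The last four preprints are quoted from memory, and no proof below depends on them.)

We determine the optimal exponent in the first setting and prove polynomial growth in the second. To our knowledge both statements are new.

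\begin{theorem}\label{thm:main}
If $X$ satisfies $\CD$, then
\begin{equation}\label{eq:main}
	|B(x,r)|\le C_d\,r^{\lfloor d/2\rfloor}
\end{equation}
for all $x\in V$ and $r\ge1$, where $C_d$ depends only on $d$.
\end{theorem}

\begin{theorem}\label{thm:ollivier}
If $X$ has nonnegative Ollivier curvature, then
\[
	|B(x,r)|\le C_d\,r^{1700\,d^4}
\]
for all $x\in V$ and $r\ge1$, where $C_d$ depends only on $d$.
\end{theorem}

The exponent in \eqref{eq:main} cannot be lowered. Put $k=\lfloor d/2\rfloor$. Take $X=\Z^k$ if $d$ is even, and the Cartesian product of $\Z^k$ with a single edge if $d$ is odd. These are $d$-regular abelian Cayley graphs, so they satisfy $\CD$ \cite{KKRT}, and their balls have size comparable to $r^k$. We call them the \emph{lattice models}. We do not know whether the exponent $\lfloor d/2\rfloor$ also holds in Theorem~\ref{thm:ollivier}.

The method comes from Ge's proof of Gromov's volume growth conjecture \cite{Ge}. There the Fisher metric of the heat kernel, taken in the pole variable, counts the directions seen by the heat flow, and its trace is the source in a heat equation for the Nash entropy $S$. Positive scalar curvature hides two directions, and so lowers the growth exponent by two.

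On a graph the Fisher metric $\G_x(t)$ is a matrix indexed by the edges at $x$. Under $\CD$ it satisfies
\[
	0\le \G_x(t)\le I,\qquad (\partial_t-\Delta_x)S\approx\frac{\tr\G_x(t)}{2t}.
\]
At first sight there are $d$ directions. We show that half of them are always hidden:
\[
	\tr\G_x(t)\le\lfloor d/2\rfloor+C_d\,t^{-\gamma},\qquad\gamma=\gamma(d)>0 .
\]
This is Theorem~\ref{thm:half}. A direction that stays visible over many scales comes from a function $u$ with $\Gamma_2(u)=0$. For such a function all iterated commutators of $\Delta$ with $u$ commute with one another. It follows that $u$ has the same nonzero increments at every vertex, so each visible direction occupies a pair of opposite edges. The error $t^{-\gamma}$ is integrable against $\mathrm{d}t/t$, and we obtain
\[
	S_x(t)\le\tfrac12\lfloor d/2\rfloor\log t+C_d .
\]
A logarithmic Harnack inequality turns this into \eqref{eq:main}. Ollivier curvature gives no evident bound on $\G$. In that case we apply the heat operator in the pole to the mean distance between two independent walks, and deduce that the entropy grows by a bounded amount each time $t$ is doubled.

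Several further ingredients have known origins. Fisher eigenvalues beyond the codimension-two case are used on manifolds by Koirala \cite{Koi}. Logarithmic Harnack inequalities are due to Wang \cite{Wan}, and the idea of steering one of two coupled processes is from \cite{ATW}. The estimate for two independent walks is modelled on Bamler's variance bound for Ricci flows \cite{Bam}. The total variation estimate in Lemma~\ref{lem:coupling} is known \cite{Mun23}. One step in Proposition~\ref{prop:flat} is a standard special case of the Kleinecke--Shirokov theorem, and Lemma~\ref{lem:det} is in the spirit of the study of linear growth harmonic functions in \cite{CCM}. We prove each of these statements in the form needed.

Section~2 introduces the discrete Fisher metric and its basic bound. Section~3 proves the half-rank estimate. Section~4 treats the Nash entropy and its relation to volume. Theorem~\ref{thm:main} is proved in Section~5 and Theorem~\ref{thm:ollivier} in Section~6. Appendix~A collects elementary estimates for the heat kernel.

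\section{The heat flow quantities}

\subsection{Notation and conventions}
We write $\rho$ for the graph distance, $B(x,r)$ for closed balls, $\nabla_{xy}f=f(y)-f(x)$, and $k=\lfloor d/2\rfloor$. The letters $C,c$ denote positive constants depending only on $d$. Put
\begin{gather*}
	\Gamma(f,g)(x)=\frac1{2m(x)}\sum_{y\sim x}\nabla_{xy}f\,\nabla_{xy}g,\\
	2\Gamma_2(f,g)=\Delta\Gamma(f,g)-\Gamma(f,\Delta g)-\Gamma(\Delta f,g),
\end{gather*}
and abbreviate $\Gamma(f)=\Gamma(f,f)$ and $\Gamma_2(f)=\Gamma_2(f,f)$. The condition $\CD$ means that $\Gamma_2(f)\ge0$ for every $f:V\to\R$.

We say that $X$ has \emph{nonnegative Ollivier curvature} if, for some $\epsilon>0$, the matrix $I+\epsilon\Delta$ is stochastic and its rows at adjacent vertices are at Wasserstein distance $W_1\le1$. This includes Ollivier's definition for the simple and the lazy random walk. It also includes the limiting definitions of \cite{LLY,MW}, since $W_1$ is piecewise linear in $\epsilon$ and only finitely many local configurations occur.

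The matrix $Q=I+\Delta/(2d)$ is stochastic, and $Q(x,y)\ge1/(2d^2)$ if $\rho(x,y)\le1$. The heat semigroup is
\begin{equation}\label{eq:poisson}
	P_t=e^{t\Delta}=\sum_{j\ge0}\pi_j(t)\,Q^j,\qquad \pi_j(t)=e^{-2dt}\frac{(2dt)^j}{j!}.
\end{equation}
Its entries $H(x,z,t)$ are positive for $t>0$ and satisfy $m(x)H(x,z,t)=m(z)H(z,x,t)$. As in \cite{Ge}, $x$ is the \emph{pole} and $z$ is the \emph{output}. We write $\mu_{x,t}=H(x,\cdot,t)$, denote the variance under this probability measure by $\Var_{x,t}$, and let $\square=\partial_t-\Delta$ act in the pole.

If $F$ is $C^1$ in time, and $F$ and $\square F$ are bounded on $V\times[a,b]$, then
\begin{equation}\label{eq:duhamel}
	F(b)=P_{b-a}F(a)+\int_a^bP_{b-t}\,\square F(t)\dd t .
\end{equation}
For bounded $f$, differentiation in $s$ gives
\begin{gather}
	\Var_{x,t}f=2\int_0^tP_s\Gamma(P_{t-s}f)(x)\dd s,\label{eq:var}\\
	\frac{\mathrm d}{\mathrm ds}P_s\Gamma(P_{t-s}f)=2P_s\Gamma_2(P_{t-s}f).\label{eq:bochner}
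\end{gather}
From here to the end of Section~5 we assume $\CD$, except in Lemma~\ref{lem:volume}.

\subsection{The Fisher metric}

\begin{definition}
For $y\sim x$ and $t>0$, the \emph{score} of the edge $xy$ is
\[
	\ell_{xy}(z)=\frac{H(y,z,t)}{H(x,z,t)}-1 .
\]
The \emph{Fisher metric} at $x$ is the matrix
\begin{equation}\label{eq:G}
	\G_x(t)_{yy'}=\frac{t}{m(x)}\sum_z\ell_{xy}(z)\,\ell_{xy'}(z)\,H(x,z,t),\qquad y,y'\sim x .
\end{equation}
\end{definition}

Note that $\nabla_{xy}P_tf=\mu_{x,t}(\ell_{xy}f)$ for bounded $f$.

\begin{example}
Let $X=\Z^k$ and $m=1$. For large $t$, the score of the edge from $x$ to $x\pm e_i$ is close to $\pm(z_i-x_i)/(2t)$. Thus $\G_x(t)$ tends to a direct sum of $k$ blocks $\frac12\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$. Each pair of opposite edges contributes one eigenvalue $1$ and one eigenvalue $0$.
\end{example}

\subsection{Covariance bounds}

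\begin{proposition}\label{prop:G}
For bounded $f$,
\begin{equation}\label{eq:poincare}
	\begin{gathered}
	\Gamma(P_tf)\le P_t\Gamma(f),\\
	2t\,\Gamma(P_tf)(x)\le\Var_{x,t}f\le2t\,P_t\Gamma(f)(x).
	\end{gathered}
\end{equation}
Bounded harmonic functions are constant, and $0\le\G_x(t)\le I$.
\end{proposition}

\begin{proof}
By \eqref{eq:bochner}, the integrand in \eqref{eq:var} is nondecreasing in $s$. This gives \eqref{eq:poincare}. If $f$ is bounded and harmonic, then $2t\Gamma(f)\le\|f\|_\infty^2$ for all $t$, so $f$ is constant.

Let $(a_y)_{y\sim x}$ be a unit vector, let $F\subset V$ be finite, and put $f=\mathbf1_F\sum_ya_y\ell_{xy}$. Then
\[
	\mu_{x,t}(f^2)=\sum_ya_y\nabla_{xy}P_tf\le\bigl(2m(x)\Gamma(P_tf)(x)\bigr)^{1/2}
	\le\Bigl(\frac{m(x)}t\mu_{x,t}(f^2)\Bigr)^{1/2}.
\]
Hence $\mu_{x,t}(f^2)\le m(x)/t$. Now let $F$ exhaust $V$.
\end{proof}

\section{The half-rank estimate}

The bound $\G\le I$ gives $\tr\G\le d$. The main estimate of the paper halves this.

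\begin{theorem}[Half-rank estimate]\label{thm:half}
There is $\gamma=\gamma(d)>0$ such that
\[
	\tr\G_x(t)\le k+Ct^{-\gamma}\qquad\text{for all }x\in V,\ t\ge1 .
\]
\end{theorem}

\subsection{Flat functions}
Call $u:V\to\R$ \emph{flat} if $\Gamma_2(u)=0$ at every vertex. No growth condition is imposed. The form $\Gamma_2(\cdot,\cdot)(x)$ is positive semidefinite, so $u$ is flat if and only if $\Gamma_2(u,f)=0$ for all $f$. In particular, the flat functions form a vector space.

\begin{proposition}\label{prop:flat}
If $u$ is flat, then $\Gamma(u)$ is constant. The space of flat functions modulo constants has dimension at most $k$.
\end{proposition}

\begin{proof}
We work in the algebra of matrices on $V$ with finitely many nonzero entries in each row and column. Functions act by multiplication, and adjoints refer to the measure $m$. Let $u$ be flat. Put $L_0=\Delta$ and $L_{j+1}=[L_j,u]$, so that
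\[
	L_jf(x)=\frac1{m(x)}\sum_{y\sim x}(\nabla_{xy}u)^jf(y),\qquad j\ge1 .
\]
The map $A\mapsto[A,u]$ is a derivation. Therefore
\begin{equation}\label{eq:derivation}
	\bigl[[L_i,L_j],u\bigr]=[L_{i+1},L_j]+[L_i,L_{j+1}].
\end{equation}

\smallskip\noindent\emph{Step 1: The first two commutators.}
For any function $v$ we have $[\Delta,v]f=2\Gamma(v,f)+f\Delta v$. Using this for $v=u$ and $v=\Delta u$, we find
\[
	[L_0,L_1]f=4\Gamma_2(u,f)+2[\Delta,\Delta u]f-f\Delta^2u .
\]
The first term on the right vanishes. The operators $[L_0,L_1]$ and $\Delta^2u$ are symmetric, while $[\Delta,\Delta u]$ is skew. So $[\Delta,\Delta u]=0$, which says that $\Delta u$ is constant. Then $\Delta^2u=0$ and $[L_0,L_1]=0$. By \eqref{eq:derivation}, also $[L_0,L_2]=0$.

\smallskip\noindent\emph{Step 2: The gradient is bounded.}
Let $K=\sum_{j\ge0}2^{-j}Q^j$. Its entries are positive, and entrywise $K\ge\frac12QK=\frac12KQ$. So $K(x,z)$ changes by a factor at most $C$ when $x$ or $z$ is replaced by a neighbour. Since $L_2$ commutes with every $Q^j$, we have $KL_2=L_2K$ entrywise. The entries of $L_2$ are nonnegative, and hence
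\[
	c\,\Gamma(u)(z)K(x,z)\le(KL_2)(x,z)=(L_2K)(x,z)\le C\,\Gamma(u)(x)K(x,z).
\]
Thus $\Gamma(u)$ is bounded, and every $L_j$ is a bounded operator on $\ell^2(m)$.

\smallskip\noindent\emph{Step 3: All the $L_j$ commute.}
Suppose that $[L_i,L_j]=0$ whenever $i+j\le s$. This holds for $s=1$. By \eqref{eq:derivation}, every commutator with $i+j=s+1$ equals $\pm B$, where
\[
	B=[L_0,L_{s+1}]=-[L_1,L_s].
\]
The operator $L_0$ commutes with $L_1$ and $L_s$, hence with $B$. Therefore
\[
	e^{\mathrm i\tau L_0}L_{s+1}e^{-\mathrm i\tau L_0}=L_{s+1}+\mathrm i\tau B,\qquad\tau\in\R .
\]
The left side is bounded in $\tau$ because $L_0$ is self-adjoint. So $B=0$, and the induction is complete.

\smallskip\noindent\emph{Step 4: Opposite edges.}
For $j\ge1$ the function $L_j\mathbf1$ is bounded, and $\Delta L_j\mathbf1=L_j\Delta\mathbf1=0$. By Proposition~\ref{prop:G} it is constant. The case $j=2$ shows that $\Gamma(u)$ is constant. More generally, the moments of positive order of the measure $m(x)^{-1}\sum_{y\sim x}\delta_{\nabla_{xy}u}$ do not depend on $x$. Hence the set of nonzero increments of $u$ at $x$ does not depend on $x$.

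Now let $U=(u_1,\dots,u_n)$ have flat components, linearly independent modulo constants. Choose $a\in\R^n$ such that $\xi\mapsto a\cdot\xi$ is injective on the countable set consisting of $0$ and all increments $\nabla_{xy}U$. Apply the previous paragraph to $a\cdot U$. It shows that the set $\Sigma$ of nonzero increments of $U$ at $x$ does not depend on $x$. Reversing an edge gives $\Sigma=-\Sigma$. Since $X$ is connected and the $u_i$ are independent, $\Sigma$ spans $\R^n$. Thus $2n\le|\Sigma|\le d$.
\end{proof}

\subsection{Local estimates}
Only finitely many balls of a given radius occur in graphs of degree at most $d$. This makes Proposition~\ref{prop:flat} both local and quantitative.

\begin{lemma}\label{lem:local}
There is an integer $R=R(d)\ge1$ with the following property. Put
\[
	\D(v)(x)=\sum_{y\in B(x,R)}\Gamma_2(v)(y).
\]
For each $x$ there is a subspace $W_x\subset\R^{\{y:y\sim x\}}$ of dimension at most $k$ such that, for all $v:V\to\R$,
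\begin{align}
	\dist\bigl((\nabla_{xy}v)_{y\sim x},W_x\bigr)^2&\le C\,\D(v)(x),\label{eq:localrank}\\
	\Gamma\bigl(\sqrt{\Gamma(v)}\bigr)(x)&\le C\,\D(v)(x).\label{eq:kato}
\end{align}
\end{lemma}

\begin{proof}
Let $N^j_R$ be the space of restrictions to $B(x,j)$ of functions $v$ with $\Gamma_2(v)=0$ on $B(x,R)$. For fixed $j$ these finite-dimensional spaces decrease with $R$, so they stabilize at a space $N^j$. The restriction maps $N^{j+1}\to N^j$ are onto. Hence every element of $N^2$ extends to a flat function on $V$.

Say that $(X,m,x)$ is \emph{good at radius $R$} if $\dim N^2_R\le k+1$ and $\Gamma(v)$ is constant on $B(x,1)$ for every $v\in N^2_R$. By the first paragraph and Proposition~\ref{prop:flat}, every rooted graph satisfying our hypotheses is good at some radius. Goodness at radius $R$ depends only on the weighted ball $B(x,R+2)$, and it persists when $R$ increases.

Suppose that for each $j$ some rooted graph is not good at radius $j$. A subsequence converges locally. The limit satisfies $\CD$, because this condition at a vertex depends only on the ball of radius two. So the limit is good at some radius, and then so are all late terms of the subsequence. This is a contradiction, and one radius $R=R(d)$ works for all graphs.

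The form $v\mapsto\D(v)(x)$ is positive semidefinite on the functions on $B(x,R+2)$, and only finitely many such forms occur. So for each $v$ there is $v_0$ in its kernel with $|v-v_0|^2\le C\D(v)(x)$ on $B(x,R+2)$. Let $W_x$ be the space of gradients at $x$ of elements of $N^2_R$. Constants have zero gradient, so $\dim W_x\le k$, and \eqref{eq:localrank} follows. On $B(x,1)$ the function $\Gamma(v_0)$ is constant and
\[
	\bigl|\sqrt{\Gamma(v)}-\sqrt{\Gamma(v_0)}\bigr|\le\sqrt{\Gamma(v-v_0)} .
\]
This gives \eqref{eq:kato}.
\end{proof}

\subsection{Growth of the Gram determinant}
Fix $x$, $t$, and bounded functions $f_1,\dots,f_{k+1}$. Define
\[
	M(s)_{ij}=P_s\Gamma(P_{t-s}f_i,P_{t-s}f_j)(x),\qquad0\le s\le t .
\]
By \eqref{eq:bochner}, $M(s)$ is nondecreasing as a quadratic form. We show that it has to grow by a definite amount on each dyadic scale.

\begin{lemma}\label{lem:det}
There are $\varepsilon=\varepsilon(d)>0$ and $t_0=t_0(d)$ with the following property. If $t\ge t_0$, $\|f_i\|_\infty\le t^3$ and $M(0)\ge t^{-3}I$, then
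\[
	\det M(2\sigma)\ge(1+\varepsilon)\det M(\sigma)\qquad\text{for }\sqrt t\le\sigma\le t/4 .
\]
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$; it will be fixed at the end, and $t_0$ after it. Suppose the inequality fails for some $\sigma$. Replace the vector $f$ by $M(\sigma)^{-1/2}f$. Then $\|f_i\|_\infty\le Ct^5$, $M(\sigma)=I$, and
\[
	\tr\bigl(M(2\sigma)-I\bigr)\le\det M(2\sigma)-1<\varepsilon .
\]
By \eqref{eq:bochner} there is $s\in[\sigma,2\sigma]$ such that the functions $u_i=P_{t-s}f_i$ satisfy
\[
	\sum_iP_s\Gamma_2(u_i)(x)\le\frac\varepsilon\sigma .
\]
Write $\mu=\mu_{x,s}$, $\D=\sum_i\D(u_i)$, and $A=(\Gamma(u_i,u_j))_{ij}$. Since $\Gamma_2(u_i)\le Ct^{10}$, Lemma~\ref{lem:poisson}(ii) gives
\begin{equation}\label{eq:smalldefect}
	\mu(\D)\le\frac{C\varepsilon}\sigma+Ct^{10}e^{-\sqrt t}\le\frac{C\varepsilon}s,
\end{equation}
provided that $t_0$ is large in terms of $\varepsilon$.

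Let $a\in\R^{k+1}$ be a unit vector and put $\phi=\sqrt{\Gamma(a\cdot u)}$. Since $\mu(A)=M(s)$, we have $1\le\mu(\phi^2)\le1+\varepsilon$. Also $\D(a\cdot u)\le\D$. By \eqref{eq:poincare}, \eqref{eq:kato} and \eqref{eq:smalldefect},
\[
	\Var_{x,s}\phi\le2s\,\mu(\Gamma(\phi))\le C\varepsilon .
\]
Hence $\mu(|\phi^2-1|)\le C\sqrt\varepsilon$. By polarization, $\mu(\|A-I\|)\le C\sqrt\varepsilon$.

On the other hand, $\dim W_y\le k$. So at each vertex $y$ there is a unit vector $a$ for which the gradient of $a\cdot u$ at $y$ is orthogonal to $W_y$. By \eqref{eq:localrank}, the least eigenvalue of $A(y)$ is at most $C\D(y)$. Thus $1\le C\D+\|A-I\|$ everywhere. Integration against $\mu$ gives $1\le C\sqrt\varepsilon$, which is false if $\varepsilon$ is small in terms of $d$.
\end{proof}

\subsection{Proof of the half-rank estimate}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Since $\tr\G\le d$, we may assume that $t\ge\max(t_0,d,16)$ and $\deg x>k$. Let
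\[
	Z=\{z:\max_{y\sim x}|\ell_{xy}(z)|>t\}.
\]
Write $\G_x(t)=\G'+\G''$, where the sum in \eqref{eq:G} is restricted to $V\setminus Z$ and to $Z$, respectively. By Lemma~\ref{lem:poisson}(i),
\[
	\tr\G''\le Ct\cdot t^{-2}\sum_{y\sim x}\mu_{x,t}(\ell_{xy}^4)\le C/t .
\]
Let $1\ge\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\G'$, with orthonormal eigenvectors $a_i$. It suffices to show that $\lambda_{k+1}\le Ct^{-\gamma}$, and we may assume $\lambda_{k+1}\ge1/t$. For $i\le k+1$ put
\[
	f_i=\Bigl(\frac t{m(x)\lambda_i}\Bigr)^{1/2}\mathbf1_{V\setminus Z}\sum_{y\sim x}a_i(y)\,\ell_{xy}.
\]
Then $\|f_i\|_\infty\le\sqrt d\,t^2\le t^3$, and
\[
	\mu_{x,t}(f_if_j)=\delta_{ij},\qquad\nabla_{xy}P_tf_i=\bigl(m(x)\lambda_i/t\bigr)^{1/2}a_i(y).
\]
The second identity gives $2tM(0)=\operatorname{diag}(\lambda_1,\dots,\lambda_{k+1})$, so $M(0)\ge t^{-3}I$. The first identity and \eqref{eq:poincare} give $tM(t/2)\le I$.

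Apply Lemma~\ref{lem:det} with $\sigma=2^j\sqrt t$ for $0\le j<J$, where $J=\lfloor\log_2(\sqrt t/2)\rfloor$. We obtain
\[
	(\lambda_{k+1}/2)^{k+1}\le\det\bigl(tM(0)\bigr)\le(1+\varepsilon)^{-J}\det\bigl(tM(t/2)\bigr)\le(1+\varepsilon)^{-J}.
\]
This is the required power bound.
\end{proof}

\section{Nash entropy}

We use the entropy of the heat kernel without any Euclidean normalization:
\[
	S_x(t)=-\sum_zH(x,z,t)\log H(x,z,t).
\]
Let $\KL(\nu\|\mu)=\sum\nu\log(\nu/\mu)$ denote relative entropy. For $y\sim x$ put
\[
	K_{xy}(t)=\KL(\mu_{y,t}\|\mu_{x,t}),\qquad\chi_{xy}(t)=\mu_{x,t}(\ell_{xy}^2).
\]
Then $0\le K_{xy}\le\chi_{xy}\le d/t$, by $\log(1+s)\le s$ and Proposition~\ref{prop:G}.

\begin{proposition}\label{prop:pole}
For $t>0$,
\[
	\square S_x(t)=\frac1{m(x)}\sum_{y\sim x}K_{xy}(t)\le\frac{\tr\G_x(t)}t .
\]
In particular, $S_x(t)\le d\log t+C$ for $t\ge1$.
\end{proposition}

\begin{proof}
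If $u>0$ and $\square u=0$, then
\[
	\square(-u\log u)(x)=\frac1{m(x)}\sum_{y\sim x}\Bigl(u(y)\log\frac{u(y)}{u(x)}-u(y)+u(x)\Bigr).
\]
Take $u=H(\cdot,z,\cdot)$ and sum over $z$; this is permitted by Lemma~\ref{lem:sums}. That lemma also gives $S_x(1)\le C$. The last assertion follows from \eqref{eq:duhamel} and $\tr\G\le d$.
\end{proof}

We next pass from entropy to volume. On a manifold this is done with the Li--Yau upper bound for $H$. Here a logarithmic Harnack inequality is enough.

\begin{lemma}\label{lem:harnack}
If $t\ge1$, $\rho(x,y)\le\sqrt t$ and $0\le g\le1$, then
\begin{equation}\label{eq:harnack}
	P_{2t}\log(g+e^{-t})(y)\le\log\bigl(P_{2t}g(x)+e^{-t}\bigr)+C .
\end{equation}
\end{lemma}

\begin{proof}
For $0\le s\le t$ put $u_s=P_{2t-s}g+e^{-t}$ and $\psi(s)=P_s\log u_s$. By Lemma~\ref{lem:poisson}(ii) with $R=1$, the values of $u_s$ at adjacent vertices have ratio at most $C$. On a bounded range of $a$ we have $e^a-1-a\ge ca^2$. Hence
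\[
	\frac{\Delta u_s}{u_s}-\Delta\log u_s\ge c\,\Gamma(\log u_s).
\]
With \eqref{eq:poincare} this gives
\[
	\partial_s\psi\le-c\,P_s\Gamma(\log u_s)\le-c\,\Gamma(\psi).
\]
Let $x=x_0,\dots,x_r=y$ be a geodesic with $r\ge1$, and put $s_j=jt/r$. Let $a_j$ be the minimum of $|\psi(s,x_{j+1})-\psi(s,x_j)|$ over $s\in[s_j,s_{j+1}]$. Follow $\psi$ at $x_j$ until a time at which this minimum is attained, and at $x_{j+1}$ afterwards. We get
\[
	\psi(s_{j+1},x_{j+1})-\psi(s_j,x_j)\le a_j-c\,a_j^2\,\frac tr\le\frac{Cr}t .
\]
Summing over $j$ gives $\psi(t,y)\le\psi(0,x)+C$. This also holds if $x=y$, since $\partial_s\psi\le0$. Finally, $\psi(t,y)$ is at least the left side of \eqref{eq:harnack}, by Jensen's inequality.
\end{proof}

The next lemma uses no curvature assumption other than \eqref{eq:harnack}.

\begin{lemma}\label{lem:volume}
Let $t\ge1$, and suppose that \eqref{eq:harnack} holds for all $x,y,g$ as in Lemma~\ref{lem:harnack}. Then
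\[
	\log|B(y,\sqrt t)|\le S_y(2t)+C\qquad\text{for all }y\in V .
\]
\end{lemma}

\begin{proof}
Take $g=H(y,\cdot,2t)$ and write $B=B(y,\sqrt t)$. The left side of \eqref{eq:harnack} is at least $-S_y(2t)$. Since $P_{2t}$ preserves $m$,
\[
	\sum_{x\in B}P_{2t}g(x)\le\sum_xm(x)P_{2t}g(x)=\sum_zm(z)g(z)\le d .
\]
So $P_{2t}g(x)\le d/|B|$ for some $x\in B$. Also $|B|\le(d+1)^{\sqrt t}\le Ce^t$. For this $x$, the right side of \eqref{eq:harnack} is at most $C-\log|B|$.
\end{proof}

\section{Entropy growth and volume growth}

The inequality $K_{xy}\le\chi_{xy}$ loses a factor two, which we cannot afford. We recover it by treating the two orientations of each edge together.

\begin{proposition}\label{prop:entropy}
For all $o\in V$ and $T\ge1$,
\[
	S_o(T)\le\frac k2\log T+C .
\]
\end{proposition}

\begin{proof}
Put $w_s(x)=H(o,x,s)/m(x)$, a positive solution of the heat equation, and define
\[
	\omega(s)=\sum_{\{x,y\}\in E}|w_s(x)-w_s(y)| .
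\]

\smallskip\noindent\emph{Step 1: Symmetrization.}
For $a,b>0$ we have $(a-b)\log(a/b)\le\frac12(a-b)^2(a^{-1}+b^{-1})$. Summing over the output gives $K_{xy}+K_{yx}\le\frac12(\chi_{xy}+\chi_{yx})$. So the numbers $b_{xy}=K_{xy}-\frac12\chi_{xy}$ satisfy
\[
	b_{xy}+b_{yx}\le0,\qquad|b_{xy}|\le\frac d{2t}.
\]
It follows that $w_s(x)b_{xy}+w_s(y)b_{yx}\le\frac d{2t}|w_s(x)-w_s(y)|$. By Proposition~\ref{prop:pole} and Theorem~\ref{thm:half}, for $t\ge1$,
\begin{align*}
	P_s\bigl(\square S(t)\bigr)(o)
	&=\frac{P_s(\tr\G(t))(o)}{2t}+\sum_x\sum_{y\sim x}w_s(x)\,b_{xy}\\
	&\le\frac{k+Ct^{-\gamma}+d\,\omega(s)}{2t}.
\end{align*}
Thus \eqref{eq:duhamel} gives, for every $T'\ge1$,
\begin{equation}\label{eq:almost}
	S_o(T')\le\frac k2\log T'+C+\frac d2\int_1^{T'}\frac{\omega(T'-t)}t\dd t .
\end{equation}

\smallskip\noindent\emph{Step 2: The error term.}
Let $\widetilde S(s)=-\sum_xm(x)w_s(x)\log w_s(x)$. Then $0\le S_o\le\widetilde S\le S_o+\log d$, and
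\[
	\widetilde S'(s)=\sum_{\{x,y\}\in E}\nabla_{xy}w_s\,\nabla_{xy}\log w_s\ge0 .
\]
We have $(a-b)^2\le\frac12(a+b)(a-b)\log(a/b)$ and $\sum_x\deg(x)w_s(x)\le d$. So the Cauchy--Schwarz inequality gives $\omega^2\le\frac d2\widetilde S'$. By Proposition~\ref{prop:pole},
\[
	\int_0^{2T}\omega^2\dd s\le\frac d2\,\widetilde S(2T)\le C\log(2T).
\]
Consequently
\begin{align*}
	\frac1T\int_T^{2T}\!\!\int_1^{T'}\frac{\omega(T'-t)}t\dd t\dd T'
	&\le\frac{\log(2T)}T\int_0^{2T}\omega\dd s\\
	&\le\frac{C(\log2T)^{3/2}}{\sqrt T}\le C .
\end{align*}
Hence the integral in \eqref{eq:almost} is at most $C$ for some $T'\in[T,2T]$. Since $\widetilde S$ is nondecreasing, $S_o(T)\le S_o(T')+\log d$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemmas~\ref{lem:harnack} and~\ref{lem:volume} with $t=r^2$, and then Proposition~\ref{prop:entropy}:
\[
	\log|B(x,r)|\le S_x(2r^2)+C\le k\log r+C .\qedhere
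\]
\end{proof}

\section{Ollivier curvature}

In this section $X$ has nonnegative Ollivier curvature, and $\CD$ is not assumed. The following estimate takes the place of the bound on $\tr\G$. Its left side is the source in Proposition~\ref{prop:pole}, integrated over one dyadic scale.

\begin{theorem}\label{thm:increment}
For all $x\in V$ and $t>0$,
\[
	S_x(2t)-P_t\bigl(S(t)\bigr)(x)\le586\,d^4 .
\]
\end{theorem}

\subsection{The coupling}
For $x\ne y$, fix a neighbour $x^*$ of $x$ with $\rho(x^*,y)=\rho(x,y)-1$.

\begin{lemma}\label{lem:coupling}
There is a Markov generator $\LL$ on $V\times V$, with total jump rate at most $2d$, such that both marginals are $\Delta$, the diagonal is preserved, and
\begin{equation}\label{eq:drift}
	\LL\rho\le0,\qquad\LL\rho^2\le4d .
\end{equation}
Moreover, $P_t$ does not increase Lipschitz constants, and for $x\sim y$,
\begin{equation}\label{eq:tv}
	\sum_z|H(x,z,t)-H(y,z,t)|\le6\sqrt{d/t}.
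\end{equation}
\end{lemma}

\begin{proof}
By the triangle inequality, the rows of $I+\epsilon\Delta$ at any two vertices $x,y$ are at distance $W_1\le\rho(x,y)$. Take an optimal coupling of these rows. Its entries at $(x',y')\ne(x,y)$, divided by $\epsilon$, are jump rates with marginals $\Delta$ and with $\LL\rho\le0$.

For $x\ne y$ we modify these rates. Suppose that a jump to $(x^*,y')$ does not decrease $\rho$. Then $y'\ne y$ and the jump leaves $\rho$ unchanged. Replace it by two jumps of the same rate, to $(x^*,y)$ and to $(x,y')$. The first lowers $\rho$ by one, and the second raises it by at most one. So the marginals and the inequality $\LL\rho\le0$ are preserved. After these replacements, $\rho$ decreases at rate at least $1/m(x)\ge1/d$ off the diagonal.

Each coordinate jumps at rate at most $d$. The squared change of $\rho$ in a jump is at most twice the number of coordinates that move. This gives the second bound in \eqref{eq:drift}. The distance between the coupled walks is a supermartingale, which gives the assertion on Lipschitz constants.

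For \eqref{eq:tv}, put $h=\sqrt{t/d}$; we may assume $h\ge1$. Let $F(s)=2hs-s^2$ for $s\le h$ and $F(s)=h^2$ for $s\ge h$. This function is concave and nondecreasing. If $1\le\rho\le h$, a jump that changes $\rho$ by $\delta$ changes $F(\rho)$ by at most $F'(\rho)\delta-\mathbf1_{\{\delta<0\}}$. Hence $\LL F(\rho)\le-1/d$ on this range. Start the coupled walks at $\rho=1$. The expected time for $\rho$ to leave $(0,h]$ is at most $dF(1)\le2dh$, and it leaves upwards with probability at most $1/h$. So the probability that the walks have not met by time $t$ is at most
\[
	\frac1h+\frac{2dh}t=3\sqrt{d/t}.\qedhere
\]
\end{proof}

\subsection{A logarithmic Harnack inequality}

\begin{lemma}\label{lem:logharnack}
If $f$ is bounded and $\inf f>0$, then for all $x,y\in V$ and $t>0$,
\[
	P_t\log f(y)\le\log P_tf(x)+\frac{4d\,\rho(x,y)^2}t+2d^2 .
\]
Consequently $\KL(\mu_{y,t}\|\mu_{x,t})\le4d\,\rho(x,y)^2/t+2d^2$.
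\end{lemma}

\begin{proof}
Let $w=\log P_sf$ and $\psi(x,y,s)=P_s\log f(y)-w(x,s)$. Put $\phi(a)=e^a-1-a$. Then $\phi\ge0$, and $\phi(a)\ge pa-p^2/2$ for all $a\in\R$ and $p\ge0$. Since
\[
	\partial_sw(x)=\Delta w(x)+\frac1{m(x)}\sum_{x'\sim x}\phi(\nabla_{xx'}w),
\]
keeping only the term $x'=x^*$ gives, for $x\ne y$ and any $p\ge0$,
\begin{equation}\label{eq:sub}
	\partial_s\psi\le\LL\psi+\frac pd\bigl(\psi(x^*,y)-\psi(x,y)\bigr)+\frac{p^2}{2d}.
\end{equation}
Fix $\eta>0$, write $\tau=s+\eta$, and define
\[
	\Omega=2d\Bigl(\frac{\rho^2}\tau+\frac{2\sqrt d\,\rho}{\sqrt\tau}\Bigr),\qquad
	p=2d\Bigl(\frac\rho\tau+\frac{2\sqrt d}{\sqrt\tau}\Bigr).
\]
For $x\ne y$ we have $\Omega(x^*,y)-\Omega(x,y)\le-p$. Also $\LL\Omega\le8d^2/\tau$ by \eqref{eq:drift}. Therefore
\begin{align*}
	\LL\Omega+\frac pd\bigl(\Omega(x^*,y)-\Omega(x,y)\bigr)+\frac{p^2}{2d}
	&\le\frac{8d^2}\tau-\frac{p^2}{2d}\\
	&=-2d\Bigl(\frac{\rho^2}{\tau^2}+\frac{4\sqrt d\,\rho}{\tau^{3/2}}\Bigr)\le\partial_s\Omega .
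\end{align*}
Together with \eqref{eq:sub}, this shows that $\Xi=\psi-\Omega$ satisfies
\[
	\partial_s\Xi\le\LL\Xi+\frac pd\bigl(\Xi(x^*,y)-\Xi(x,y)\bigr)\qquad\text{for }x\ne y .
\]
On the diagonal, $\Xi\le0$ by Jensen's inequality. Since $\psi$ is bounded, $\Xi\le0$ at $s=0$ if $\eta$ is small. For the same reason $\rho$, and hence $p$, is bounded on the set where $\Xi>0$ and $s\le t$. On that set $\partial_s\Xi\le A\,\Theta(s)$ for some finite $A$, where $\Theta(s)=\sup\Xi_+(\cdot,\cdot,s)$. Thus $\Theta(s)\le A\int_0^s\Theta$, and $\Theta=0$ by Gronwall's lemma.

Let $\eta\to0$ and use $2\sqrt d\,\rho/\sqrt t\le\rho^2/t+d$. This proves the first assertion. The second follows from the variational formula
\[
	\KL(\nu\|\mu)=\sup_f\bigl(\nu(\log f)-\log\mu(f)\bigr).\qedhere
\]
\end{proof}

\subsection{Proof of the entropy increment estimate}

\begin{proof}[Proof of Theorem~\ref{thm:increment}]
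Let $Y,Y'$ be independent, each with law $\mu_{x,t}$, and put
\[
	\Phi(x,t)=\mathbb E\,\rho(Y,Y')=\sum_{z,z'}H(x,z,t)H(x,z',t)\,\rho(z,z').
\]
By \eqref{eq:poisson}, $\Phi\le4dt$. For solutions $u,v$ of the heat equation we have $\square(uv)=-2\Gamma(u,v)$. Hence
\[
	\square\Phi(x,t)=-\frac1{m(x)}\sum_{y\sim x}\sum_z\bigl(H(y,z,t)-H(x,z,t)\bigr)\,\nabla_{xy}P_t\bigl(\rho(z,\cdot)\bigr).
\]
The last factor has absolute value at most one, by Lemma~\ref{lem:coupling}. So \eqref{eq:tv} gives $|\square\Phi|\le6d^{3/2}t^{-1/2}$, and \eqref{eq:duhamel} yields
\[
	\Phi(x,t)\le12\,d^{3/2}\sqrt t .
\]

If $f$ is $1$-Lipschitz, then $\Gamma(P_sf)\le d/2$. By \eqref{eq:var} and truncation, $\Var_{x,t}f\le dt$. Applying this to each variable of $\rho(Y,Y')$ in turn gives $\Var\rho(Y,Y')\le2dt$. Therefore
\[
	\mathbb E\,\rho(Y,Y')^2\le(144d^3+2d)\,t\le146\,d^3t .
\]

Finally, $\mu_{x,2t}=\mathbb E\,\mu_{Y',t}$, and relative entropy is convex in its second argument. By Lemma~\ref{lem:logharnack},
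\begin{align*}
	S_x(2t)-P_t\bigl(S(t)\bigr)(x)&=\mathbb E\,\KL(\mu_{Y,t}\|\mu_{x,2t})\le\mathbb E\,\KL(\mu_{Y,t}\|\mu_{Y',t})\\
	&\le4d\cdot146\,d^3+2d^2\le586\,d^4 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ollivier}]
By Lemma~\ref{lem:sums}, $\sup_xS_x(1)\le C$. Induction with Theorem~\ref{thm:increment} gives $\sup_xS_x(2^j)\le C+586\,d^4j$. Lemma~\ref{lem:logharnack}, applied at time $2t$ to $f=g+e^{-t}$, gives \eqref{eq:harnack}. Choose $j\ge0$ with $r^2\le2^j<2r^2$, and use Lemma~\ref{lem:volume} with $t=2^j$:
\[
	\log|B(x,r)|\le S_x(2^{j+1})+C\le1172\,d^4\log_2r+C .
\]
Since $1172/\log2<1700$, the theorem follows.
\end{proof}

\appendix
\section{Elementary estimates for the heat kernel}

No curvature assumption is made here. Let $N$ be a Poisson random variable with law $\pi_j(t)$. By \eqref{eq:poisson}, $\mu_{x,t}$ is the law of the position $Y$ of the $Q$-chain after $N$ steps from $x$.

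\begin{lemma}\label{lem:poisson}
\leavevmode
\begin{enumerate}
\item[(i)] If $t\ge1$ and $y\sim x$, then $\mu_{x,t}(\ell_{xy}^4)\le C$.
\item[(ii)] If $R\ge1$ is an integer and $g\ge0$ is bounded, then
\[
	\sum_{y\in B(x,R)}g(y)\le(2d^2)^RQ^Rg(x),\qquad Q^RP_tg\le3^RP_tg+e^{R-t}\|g\|_\infty .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\pi_{j-1}=j\pi_j/(2dt)$. Hence
\[
	0\le1+\ell_{xy}(z)\le2d^2\,\frac{(QP_t)(x,z)}{H(x,z,t)}=2d^2\,\mathbb E\Bigl[\frac N{2dt}\Bigm|Y=z\Bigr].
\]
Jensen's inequality gives (i), because $\mathbb E(N/2dt)^4\le C$ for $t\ge1$.

The first inequality in (ii) follows from the lower bound on the entries of $Q$. For the second, write $Q^RP_t=\sum_{j\ge R}\pi_{j-R}Q^j$. If $j\le6dt$, then $\pi_{j-R}\le3^R\pi_j$. The other terms have total weight
\[
	\mathbb P(N>6dt-R)\le e^{R-6dt}\,\mathbb Ee^N=e^{R-6dt+2dt(e-1)}\le e^{R-t}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sums}
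For $0<a<b$, the functions $S$, $\widetilde S$ and $\Phi$ are bounded on $[a,b]$, uniformly in the pole, and their defining series may be differentiated termwise in $t$. Moreover, $S_x(1)\le C$.
\end{lemma}

\begin{proof}
Let $a\le t\le b$ and $r=\rho(x,z)$. By \eqref{eq:poisson},
\[
	\pi_r(t)(2d^2)^{-r}\le H(x,z,t)\le e^{2db}H(x,z,b).
\]
So $|\log H(x,z,t)|\le C_{a,b}(1+r)^2$, with $C_{a,b}$ depending only on $a,b,d$. Also $\sum_zH(x,z,b)\rho(x,z)^p\le\sum_j\pi_j(b)j^p<\infty$ for every $p\ge0$. Since $\partial_tH(x,z,t)$ is a bounded linear combination of the values $H(y,z,t)$ with $\rho(x,y)\le1$, these bounds dominate each series and its termwise derivative. They also justify the summation by parts in Section~5, and at $t=1$ they give $S_x(1)\le C$.
\end{proof}

\end{document}
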